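# Multidimensional Stability of Strong Planar Viscous Shocks for the Barotropic Navier–Stokes Equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every planar viscous shock of sufficiently large Mach number for the barotropic Navier–Stokes equations in $\mathbb R^d$, $d\ge2$, satisfies the uniform Evans stability condition. Such a shock is therefore nonlinearly asymptotically stable in the whole space under small localized perturbations, without periodicity or zero-mass conditions. The result holds for every $\gamma>1$ and for all constant viscosity coefficients with $|\eta|\le\mu$, which includes Stokes' hypothesis. The proof uses no numerical computation. The main obstacle is a corrugation wave of the front that is neutral in the strong shock limit; we show that the first corrections to its dispersion relation have the stabilizing sign.

## 1. Introduction

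We study the compressible barotropic Navier–Stokes equations

$$
\begin{cases}\partial_t\rho+\operatorname{div}(\rho\mathbf V)=0,\\ \partial_t(\rho\mathbf V)+\operatorname{div}(\rho\mathbf V\otimes\mathbf V)+\nabla(a\rho^\gamma)=\mu\Delta\mathbf V+(\mu+\eta)\nabla\operatorname{div}\mathbf V\end{cases}\tag{1.1}
$$

in $\mathbb R^d$, $d\ge2$. Here $\rho$ is the density, $\mathbf V$ is the velocity, $a>0$ and $\gamma>1$. The viscosity coefficients are constants with

$$\mu>0,\qquad |\eta|\le\mu.\tag{1.2}$$

Stokes' hypothesis is $\eta=-2\mu/d$. In three dimensions, (1.2) allows any bulk viscosity between $0$ and $5\mu/3$.

By a theorem of Majda [13], all shocks of the corresponding Euler system are multidimensionally stable. A long-standing question, discussed in [10], is whether their viscous profiles remain stable when the amplitude is large.

In one dimension the question is well understood. Matsumura–Nishihara [15] treated a restricted range of amplitudes. Mascia–Zumbrun [14] reduced nonlinear stability to a spectral condition, which Barker–Humpherys–Rudd–Zumbrun [1] checked numerically. Humpherys–Lafitte–Zumbrun [9] proved it for large Mach number, and He–Huang [5] handled arbitrary amplitude for zero-mass perturbations. Recently Humpherys [8] proved one-dimensional spectral stability of strong heat-conducting shocks. For the superposition of a weak shock and a rarefaction, see Kang–Vasseur–Wang [12].

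In several dimensions, the unconditional results for (1.1) concern weak shocks. On $\mathbb R\times\mathbb T^2$, the $a$-contraction method gives the stability of one weak shock (Wang–Wang [18]), of two weak shocks (Kang–Lee [11]), and of a weak shock combined with a weak rarefaction (Shi–Wang [17]). See also Freistühler–Szmolyan [2] for artificial viscosity, and Huang–Xu [7] for the heat-conducting system in $\mathbb R^3$.

For large amplitude there is a conditional theory. If the profile satisfies the uniform Evans condition, then it is nonlinearly stable (Zumbrun [19], Nguyen [16]), and the vanishing viscosity limit to curved shocks can be justified (Guès–Métivier–Williams–Zumbrun [4]). Humpherys–Lyng–Zumbrun [10] gave numerical evidence for this condition for the full ideal gas equations. To our knowledge, it has not been proved for large-amplitude Navier–Stokes shocks in dimension $d\ge2$.

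In this paper we prove the condition for all sufficiently strong shocks of (1.1). We use the scaling of [9]. If $\varepsilon^{-1}$ is the compression ratio, the profile consists of a nearly pressureless precursor of width one, followed by a layer of width about $\varepsilon$.

In one dimension, stability follows from the limiting problem. In several dimensions it does not. The front carries a wave of transverse wave number $k$ and frequency of order $\sqrt\varepsilon\,k$ that is neutral at leading order. Its stability is decided by terms of relative size $\sqrt\varepsilon+\varepsilon^{1/4}k^{1/2}$. The proof has three ingredients.

1. A weighted coercivity estimate solves the problem in the precursor uniformly in the frequencies.
2. A positivity argument determines the signs of the stresses that the precursor exerts on the front, for every $k$.
3. In terms of the particle displacement, the thin layer and the downstream gas reduce to two scalar relations, with errors smaller than the damping.

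The displacement variable is classical in hydrodynamic stability [3], as is the effective viscous flux [6].

Section 2 describes the profile and the eigenvalue problem and states the main result. Section 3 collects some inequalities and reduces the theorem to Proposition 3.2, which is proved in Section 4.

## 2. Preliminaries and main result

### 2.1. Planar viscous shock

After a Galilean transformation, a rotation and a rescaling, a planar viscous shock takes the form

$$\bar\rho=1/v(x),\qquad\bar{\mathbf V}=v(x)e_1,\qquad x=x_1,\qquad v(-\infty)=1,\qquad v(+\infty)=\varepsilon\in(0,1),$$

with $2\mu+\eta=1$. Then (1.2) becomes

$$\sigma:=1/\mu\in[1,3],$$

and $v$ is the decreasing solution of

$$v'=v-1+P,\qquad P:=a(v^{-\gamma}-1),\qquad a=\frac{(1-\varepsilon)\varepsilon^\gamma}{1-\varepsilon^\gamma}.\tag{2.1}$$

The upstream Mach number is $M=(\gamma a)^{-1/2}$, so $M\to\infty$ exactly when $\varepsilon\to0$. We put

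$$\kappa:=\gamma av^{-\gamma},\qquad L:=\log(1/\varepsilon),$$

and fix the translation by $v(0)=\varepsilon L$. Subscripts $\pm$ denote limits at $\pm\infty$.

**Lemma 2.1.** *For small $\varepsilon$ the following hold.*

1. *On $\mathbb R$ we have $v+|v'|=1-P$, $\ 0\le P\le(1-v)\kappa$, $\ \kappa\le\gamma\varepsilon/v$, and $v''=(1-\kappa/v)v'$. Also $\kappa_+=\gamma+O(\varepsilon)$.*
2. *On $x\le0$ we have $\kappa\le\gamma/L$ and $c\min\{1,\varepsilon L+|x|\}\le v\le\varepsilon L+|x|$. Both $1-v$ and $|v'|$ converge uniformly to $e^x$ as $\varepsilon\to0$.*
3. *On $x\ge0$ we have $|v'|+|\kappa-\kappa_+|+(v-\varepsilon)/\varepsilon\le CLe^{-x/(2\varepsilon L)}$.*

*Proof.* Part (1) follows from (2.1), $a\le\varepsilon^\gamma$ and $1-v^\gamma\le\gamma(1-v)$. On $x\le0$ it gives $1-\gamma/L\le(\log(1-v))'\le1$, and hence (2).

As a function of $v$, $|v'|$ is concave, vanishes at $\varepsilon$, and is at least $1/2$ at $\varepsilon L$. Thus $|v'|\ge(v-\varepsilon)/(2\varepsilon L)$ on $x\ge0$. Since $|v'|+|\kappa-\kappa_+|\le C(v-\varepsilon)/\varepsilon$, we obtain (3). ∎

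### 2.2. The eigenvalue problem

By rotation invariance it suffices to consider perturbations proportional to $e^{\lambda t+ikx_2}$ with $k\ge0$. Let $(\ell,u,iz)$ be the amplitude of the perturbation of $(\log\rho,V_1,V_2)$, and put

$$D:=\lambda+v\partial_x,\qquad m:=\ell+u/v,\qquad g:=u'-kz-\kappa\ell,\qquad\Omega:=z'-ku.$$

The last three quantities represent the mass flux, the effective viscous flux and the vorticity. The linearized equations are

$$D\ell=kz-v(u/v)',\qquad v^{-1}Du+v'm=g'+\mu k\Omega,\qquad v^{-1}Dz=kg+\mu\Omega'.\tag{2.2}$$

We consider the frequencies

$$\mathcal F:=\{(k,\lambda):k\ge0,\ \operatorname{Re}\lambda\ge0\}\setminus\{(0,0)\}.$$

An *eigenfunction* is a nonzero solution of (2.2) that decays exponentially at $\pm\infty$. Any further velocity component $y$ solves $v^{-1}Dy=\mu(y''-k^2y)$. Multiplying by $\bar y$ and integrating shows that $y=0$ if it decays.

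System (2.2) has order five. Its characteristic exponents $s$ at $\pm\infty$ are the roots of

$$\Lambda=\mu v_\pm(s^2-k^2)\qquad\text{or}\qquad\Lambda^2=v_\pm(\Lambda+\kappa_\pm)(s^2-k^2),\qquad\Lambda:=\lambda+v_\pm s.\tag{2.3}$$

**Lemma 2.2.** *Let $(k,\lambda)\in\mathcal F$. No root of (2.3) is purely imaginary, and each of the equations has a root with $\operatorname{Re}s>0$. For small $\varepsilon$, eigenfunctions and their derivatives are $O(e^{3x/4})$ as $x\to-\infty$.*

*Proof.* If $s$ is imaginary, then (2.3) forces $\operatorname{Re}\Lambda<0$ unless $s=k=\lambda=0$. For real $\lambda>0$ each equation has a root $s>k$, and $\mathcal F$ is connected. This proves the first two claims.

Let $s=r+i\omega$, $r>0$, be an exponent at $-\infty$. Write $\Lambda=\Lambda_1+i\Lambda_2$, so that $\Lambda_1\ge r$. The first equation gives $r\le\mu r^2$. The second, multiplied by $\bar\Lambda$, gives

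$$|\Lambda|^2\Lambda_1=(|\Lambda|^2+\kappa_-\Lambda_1)(r^2-\omega^2-k^2)+2\kappa_-\Lambda_2r\omega\le(r+\kappa_-)|\Lambda|^2\Lambda_1 .$$

In both cases $r\ge1-\kappa_->3/4$. The coefficients of (2.2) converge exponentially, so the last claim follows. ∎

### 2.3. Notations

(1) Constants $c,C>0$ depend only on $\gamma$ and $\mu$, or on the sequence under consideration in a compactness argument. We write $f\lesssim h$ for $f\le Ch$, and $f\simeq h$ for $f\lesssim h\lesssim f$. The symbol $o(1)$ refers to $\varepsilon\to0$.

(2) We write $f\preceq h$, or $f=O^*(h)$, if $|f|\le L^Ch$.

(3) On $I=\mathbb R$ or $I=\mathbb R_-:=(-\infty,0)$ we use the **weighted** scalar product

$$\langle f,h\rangle:=\int_If\bar h\,e^{-x}dx,\qquad\|f\|^2:=\langle f,f\rangle.$$

The spaces $L^2(I)$, $H^1(I)$ and $H_0^1(I)$ carry this weight. For $\mathbf u=(u,z)$ we put $\|\mathbf u\|_k^2:=\|\mathbf u'\|^2+|k|^2\|\mathbf u\|^2$.

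### 2.4. Main result

The Evans function of the profile [19] vanishes at a point of $\mathcal F$ exactly when there is an eigenfunction. For a Lax shock, the *uniform Evans condition* (condition (D) of [16]) has two parts. The Evans function must have no zero in $\mathcal F$, and it must vanish to exactly first order at the origin along every ray of $\mathcal F$.

**Theorem 2.1.** *Let $\gamma>1$ and assume (1.2). There is $M_*=M_*(\gamma,\eta/\mu)$ such that every planar viscous shock of (1.1) with Mach number $M\ge M_*$ has the following properties, in every dimension $d\ge2$.*

1. *It satisfies the uniform Evans condition.*
2. *Write $\mathcal U=(\rho,\rho\mathbf V)$, let $\bar{\mathcal U}$ be the shock in its rest frame, and let $j\ge[(d-1)/2]+4$ be an integer. There are $\delta_0,C_0>0$, depending on the shock, with the following property. If*
$$E_0:=\|\mathcal U(0)-\bar{\mathcal U}\|_{L^1\cap H^j(\mathbb R^d)}\le\delta_0,$$
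*then the solution of (1.1) is global, and for $2\le r\le\infty$,*
$$\|\mathcal U(t)-\bar{\mathcal U}\|_{L^r(\mathbb R^d)}\le C_0E_0(1+t)^{-\frac{d-1}2(1-\frac1r)},\qquad\|\mathcal U(t)-\bar{\mathcal U}\|_{H^j(\mathbb R^d)}\le C_0E_0(1+t)^{-\frac{d-1}4}.$$

**Remark 2.1.** The new statement is (1). Part (2) follows from it by the conditional theorem recalled in Proposition 3.1. Part (1) also supplies, for strong shocks, the spectral hypothesis of the vanishing viscosity theory in [4].

**Remark 2.2.** The threshold $M_*$ is uniform in the transverse wave number, and the case $k=0$ is the stability theorem of [9]. The threshold is obtained by compactness and is not explicit. Shocks of intermediate strength are not covered.

## 3. Proof of the main result

### 3.1. Some inequalities

For $f\in H_0^1(I)$ we have $2\operatorname{Re}\langle f',f\rangle=\|f\|^2$. Hence

$$\|f\|\le2\|f'\|,\qquad\|2f'-f\|\le2\|f'\|,\qquad\|f'\pm kf\|^2=\|f'\|^2+(k^2\pm k)\|f\|^2.\tag{3.1}$$

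For every $f\in H^1(I)$, integration by parts gives

$$2\operatorname{Re}\langle Df,f\rangle\ge\langle(2\operatorname{Re}\lambda+1-P)f,f\rangle.\tag{3.2}$$

Since $\kappa\ge P$, it follows that

$$\|f\|\le2\|(D+\kappa)f\|\qquad\text{if }\operatorname{Re}\lambda\ge0.\tag{3.3}$$

**Lemma 3.1.** *Let $I=\mathbb R_-$ and $\operatorname{Re}\lambda\ge-1/L$. The inverses of $D$, $D+\kappa$ and $D-v'$, defined by integration from $-\infty$, have norm $O(1)$ on $L^2(I)$ and norm $O^*(1)$ on $e^{x/2}L^\infty$. Moreover,*

$$\|f-Df\|\le(1+o(1))\|Df\|\qquad\text{for }f\in H^1(I),\tag{3.4}$$

$$\|f/v\|\lesssim\|f'\|,\qquad\|v(f/v)'\|=(1+o(1))\|f'\|\qquad\text{for }f\in H^1_0(I).\tag{3.5}$$

*Proof.* The $L^2$ bounds and (3.4) follow from (3.2), because $P\le\gamma/L$. The pointwise bounds follow from Duhamel's formula and $\int_y^xv^{-1}\lesssim L+|x-y|$. For (3.5), integration by parts and $v''-v'=\kappa|v'|/v$ give

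$$\|v(f/v)'\|^2=\|f'\|^2+\langle\kappa|v'|f/v,f/v\rangle.$$

Also $\|f/v\|\lesssim\|v(f/v)'\|$, by (3.2) with $\lambda=0$. ∎

The two momentum equations in (2.2) can be written as

$$\lambda v^{-1}\mathbf u+\mathcal A\mathbf u+\big(v'm+(\kappa\ell)',\,k\kappa\ell\big)=0,\tag{3.6}$$

where

$$\mathcal A\mathbf u:=\big(u'-u''+\mu k^2u+(1-\mu)kz',\ z'-\mu z''+k^2z-(1-\mu)ku'\big).$$

For real $k$ and $\mathbf u\in H_0^1(I)$,

$$\operatorname{Re}\langle\mathcal A\mathbf u,\mathbf u\rangle=\|u'\|^2+k^2\|z\|^2+\mu(\|z'\|^2+k^2\|u\|^2)+\tfrac{1-\mu}2\|z\|^2+(1-\mu)\mathcal C,$$

with $\mathcal C:=k\operatorname{Re}\langle2z'-z,u\rangle=-k\operatorname{Re}\langle2u'-u,z\rangle$. By (3.1), $|\mathcal C|$ is bounded both by $\|z'\|^2+k^2\|u\|^2$ and by $\|u'\|^2+k^2\|z\|^2$. With $\vartheta:=\max\{0,1-2\mu\}\le1/3$, we obtain

$$\operatorname{Re}\langle\mathcal A\mathbf u,\mathbf u\rangle\ge\mu\|\mathbf u\|_k^2,\qquad\operatorname{Re}\langle\mathcal A\mathbf u,\mathbf u\rangle\ge\|u'\|^2+k^2\|z\|^2+\vartheta\mathcal C.\tag{3.7}$$

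Also $|\langle\mathcal A\mathbf u,\mathbf u\rangle|\lesssim\|\mathbf u\|_k^2$.

### 3.2. Proof of Theorem 2.1

We use the following known result. It is [19, Theorem 5.5], in the form given in the last theorem of [16, Section 1.5], specialized to (1.1).

**Proposition 3.1 (Conditional stability).** *A planar viscous shock of (1.1) that satisfies the uniform Evans condition has property (2) of Theorem 2.1.*

The structural hypotheses of that theorem are standard for (1.1). The system is symmetrizable and genuinely coupled, with characteristics of constant multiplicity. The shock is a noncharacteristic Lax shock, and $v>0$ along its profile, which is unique up to translation. The hypothesis on the glancing set holds by rotation invariance.

The main work is the following statement.

**Proposition 3.2 (Absence of eigenvalues).** *There is $\varepsilon_0>0$ such that, for $\varepsilon<\varepsilon_0$, system (2.2) has no eigenfunction with $(k,\lambda)\in\mathcal F$.*

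Given this proposition, only the behavior at the origin remains. There the leading part of the Evans function is the Lopatinski determinant of the inviscid shock, multiplied by a coefficient that is nonzero when the profile is transversal [20, 19, 4].

Transversality holds because the upstream state is a repeller of the profile system, which consists of (2.1) and $\mu V_i'=V_i$ for $i\ge2$. By [13], the Lopatinski determinant of a barotropic shock has no zero in $\mathcal F$ if $M_+^2(\rho_+/\rho_--1)<1$, where $M_+$ is the downstream Mach number. Here $M_+^2=\varepsilon/\kappa_+$, so the left side equals $(1-\varepsilon^\gamma)/\gamma<1$.

This proves (1), and Proposition 3.1 gives (2). ∎

## 4. Proof of Proposition 3.2

### 4.1. Reformulation of the problem

Let $\xi$ solve $(D-v')\xi=u$, or equivalently $D(\xi/v)=u/v$. This is the normal displacement of the fluid particles. Unless stated otherwise, $\xi$ is obtained by integration from $-\infty$. Put

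$$U:=D\xi=u+v'\xi,\qquad\theta:=\frac{v'\xi}v-\ell,\qquad n:=m-\frac{\lambda\xi}v,\qquad G:=g+v'\xi,$$

$$X:=g-u=G-U,\qquad Y:=\mu\Omega-z.$$

The first equation of (2.2) is equivalent to $Dn=kz$. Together with $v''=(1-\kappa/v)v'$, it gives

$$\begin{gathered}\xi'=\theta+n,\qquad Dn=kz,\qquad(D+\kappa)\theta=G,\\ U'-kz=D\theta+v'\xi',\qquad z'-kU=\Omega-kv'\xi.\end{gathered}\tag{4.1}$$

The momentum equations become

$$X'=\lambda U/v+v'n-k(Y+z),\qquad Y'=\lambda z/v-k(X+u).\tag{4.2}$$

The coefficients $v''$ and $v'/v$, which have size $1/\varepsilon$ in the thin layer, no longer appear.

### 4.2. Estimates at high frequencies

**Lemma 4.1.** *For small $\varepsilon$ there is no eigenfunction with $(k,\lambda)\in\mathcal F$ and either $|\lambda|\ge\varepsilon^{-3/8}$ or $k\ge\varepsilon^{-19/20}$.*

*Proof.* We take $I=\mathbb R$. All norms below are finite by Lemma 2.2.

**Case 1: $|\lambda|\ge\varepsilon^{-3/8}$.** Put $E^2:=|\lambda|\|v^{-1/2}\mathbf u\|^2+\|\mathbf u\|_k^2$. Pair (3.6) with $\mathbf u$, and take first the real part and then the modulus. By (3.7), $E^2\lesssim\|v^{-1/2}u\|^2+\|\ell\|E$. Hence

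$$E+\|g\|+\|\Omega\|\lesssim\|\ell\|.$$

From (2.2),

$$(\partial_x\pm k)\big(v(g\pm\mu\Omega)\big)=D(u\pm z)+vv'm+v'(g\pm\mu\Omega).$$

By (3.1) this gives $\|vg'\|\lesssim|\lambda|^{1/2}\|\ell\|$.

With $f:=v'u/v-g$ we have

$$(D+\kappa)\ell=f,\qquad(D+\kappa)(v\ell')=vf'+\gamma\kappa v'\ell.$$

We apply (3.3) to both equations and use $\lambda\ell=f-\kappa\ell-v\ell'$. Then

$$|\lambda|\|\ell\|\lesssim\|f\|+\|vf'\|\lesssim\|u/v\|+\|u'\|+\|g\|+\|vg'\|\lesssim\big((\varepsilon|\lambda|)^{-1/2}+|\lambda|^{1/2}\big)\|\ell\|.$$

Since $\varepsilon|\lambda|^3\ge\varepsilon^{-1/8}$, we obtain $\ell=0$, and then $\mathbf u=0$.

**Case 2: $|\lambda|\le\varepsilon^{-3/8}$ and $k\ge\varepsilon^{-19/20}$.** Put

$$H:=\|G\|+\|\Omega\|,\qquad N^2:=\int(1-P)(|n|^2+k^2|\xi|^2)e^{-x}dx.$$

Recall that $1-P=v+|v'|\ge\varepsilon$. By (3.3), $\|\theta\|\le2H$. The second line of (4.1) and (3.1) then give $\|(U,z)\|_k\lesssim H+N$. By (4.2),

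$$(\partial_x\pm k)(G\pm\mu\Omega)=v^{-1}D(U\pm z)+v'(n\pm k\xi).$$

Hence $H\lesssim\big(|\lambda|/(\varepsilon k^2)+1/k\big)(H+N)$, so that

$$H\lesssim\varepsilon^{21/40}N,\qquad k\|z\|\lesssim N.$$

Next, (4.1) gives $k\Omega=(Dn)'-k^2(D-v')\xi$. Pairing with $-\xi$, we find

$$\langle Dn,n\rangle+k^2\langle(D-v')\xi,\xi\rangle=\langle z-\Omega,k\xi\rangle-\langle kz,\theta\rangle.$$

By (3.2),

$$N^2\lesssim(H+\|z\|)\varepsilon^{-1/2}N+NH\lesssim\varepsilon^{1/40}N^2.$$

Thus $\xi=n=0$, and the solution vanishes. ∎

### 4.3. Estimates in the precursor

In this subsection and the next, $I=\mathbb R_-$. We assume

$$\operatorname{Re}\lambda\ge-1/L,\qquad|\lambda|\le\varepsilon^{-3/8},$$

and either $0\le k\le\varepsilon^{-19/20}$, or $k\in\mathbb C$ with $|k|\le1/L$. Put $Q:=2+|k|+|\lambda|$, so that $\varepsilon Q\lesssim\varepsilon^{1/20}$.

For $\mathbf u\in H^1(I)$, let $\ell\in L^2(I)$ be the solution of the first equation of (2.2). Let $\mathcal B\mathbf u$ denote the left side of (3.6).

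**Lemma 4.2.** *For $\mathbf u\in H_0^1(I)$ we have $\operatorname{Re}\langle\mathcal B\mathbf u,\mathbf u\rangle\ge c\|\mathbf u\|_k^2$.*

*Proof.* Small complex $k$ is a perturbation of $k=0$, so let $k\ge0$. Write $\mathsf a=\|u'\|$, $\mathsf b=k\|z\|$ and $h=v(u/v)'$. Since $D\ell=kz-h$,

$$m-kz=(u/v-h)+(\ell-D\ell).$$

Apply (3.4) to both brackets, with $\lambda=0$ in the first, and use (3.5). This gives

$$\|m-kz\|\le(1+o(1))(2\mathsf a+\mathsf b).$$

In the variable $y=e^x$, Poincaré's inequality on $(0,1)$ reads $\|e^xu\|\le\mathsf a/\pi$. Moreover $\operatorname{Re}\langle2u'-u,e^xu\rangle=-\int|u|^2dx\le0$. Therefore

$$\|\vartheta(2u'-u)+e^xu\|\le\big(\tfrac49+\tfrac1{\pi^2}\big)^{1/2}\mathsf a\le\tfrac34\mathsf a.$$

Up to errors $o(1)\|\mathbf u\|_k^2$, we may replace $v'$ by $-e^x$, drop the terms containing $\kappa$, and bound the real part of the term $\lambda v^{-1}\mathbf u$ below by zero. The second inequality in (3.7) then gives

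$$\begin{aligned}\operatorname{Re}\langle\mathcal B\mathbf u,\mathbf u\rangle+o(1)\|\mathbf u\|_k^2&\ge\mathsf a^2+\mathsf b^2-\operatorname{Re}\langle\vartheta(2u'-u)+e^xu,kz\rangle-\operatorname{Re}\langle m-kz,e^xu\rangle\\&\ge\big(1-\tfrac2\pi\big)\mathsf a^2-\big(\tfrac34+\tfrac1\pi\big)\mathsf a\mathsf b+\mathsf b^2.\end{aligned}$$

This quadratic form is positive definite, because $(\frac34+\frac1\pi)^2<1.15$ and $4(1-\frac2\pi)>1.45$.

The first inequality in (3.7) bounds the same left side below by $\mu\|\mathbf u\|_k^2-C(\mathsf a^2+\mathsf b^2)$. A convex combination of the two bounds proves the lemma. ∎

**Lemma 4.3.** *For each value $\mathbf u(0)$, system (2.2) has a unique solution with $\mathbf u\in H^1(I)$ and $\ell\in L^2(I)$. It is analytic in $(k,\lambda)$, and real when the parameters and the data are real. If $|\mathbf u(0)|\lesssim1$, then*

$$\|(g,\Omega,X,Y,\theta,n)\|+(1+|k|)\|(u,z,\xi)\|\lesssim Q^{1/2},\tag{4.3}$$

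$$|(X,Y,\theta,n)|\preceq Qe^{x/2},\qquad|(u,z,\xi)|\preceq\Big(\frac Q{1+|k|}\Big)^{1/2}e^{x/2}.\tag{4.4}$$

*Proof.* The qualitative statements follow from Lemma 4.2 and the Lax–Milgram theorem. For the bounds, we lift the boundary data through the displacement:

$$\xi^*:=\frac{u(0)e^{Qx}}{\lambda+Qv(0)-v'(0)},\qquad u^*:=(D-v')\xi^*,\qquad z^*:=z(0)e^{Qx}.$$

Define the other starred quantities from $\mathbf u^*$ as in Section 4.1. They satisfy (4.1).

The denominator above has modulus at least $c(1+|\lambda|)$, and $Qv\le1+Q|x|$. Hence

$$|(\xi^*,U^*,u^*,z^*)|\lesssim e^{Qx/2}.$$

Since $Dn^*=kz^*$ and $D\theta^*=QU^*-kz^*$, the starred quantities satisfy (4.3).

Write $\mathcal B\mathbf u^*$ as the residual in (4.2), and use (3.5) for the terms containing $1/v$. We obtain

$$|\langle\mathcal B\mathbf u^*,\mathbf f\rangle|\lesssim Q^{1/2}\|\mathbf f\|_k\qquad\text{for }\mathbf f\in H_0^1(I).$$

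By Lemmas 4.2 and 3.1, the remainder $\mathbf u^\circ=\mathbf u-\mathbf u^*$ satisfies

$$\|\mathbf u^\circ\|_k+\|\ell^\circ\|+\|\mathbf u^\circ/v\|+\|\xi^\circ/v\|\lesssim Q^{1/2}.$$

This proves (4.3). The second bound in (4.4) follows from $e^{-x}|f|^2\le2\|f\|\|f'\|$ and Lemma 3.1.

On $J=[x-1/Q,x]$, the means of $|X|$ and $|Y|$ are $O(Qe^{x/2})$ by (4.3). Splitting $(U,z)$ into lift and remainder gives $\int_J|(U,z)|/v\lesssim Le^{x/2}$. By (4.2), the variation of $(X,Y)$ on $J$ is therefore $O(LQe^{x/2})$. This bounds $X$ and $Y$. The bounds for $\theta$ and $n$ follow from (4.1) and Lemma 3.1. ∎

We now choose the data that will be passed to $x>0$. We are free to add a multiple of $v\exp(-\lambda\int_0^xv^{-1})$ to $\xi$. This preserves (4.1) and (4.2), and does not change $z$, $X$ or $Y$.

If $|\lambda|\le1$, we use this freedom to make $\theta$ vanish at $0$. The resulting values at $x=0$ are

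$$\xi_0=(\xi-v\theta/v')(0),\qquad\theta_0=0,\qquad n_0=(n+\lambda\theta/v')(0).$$

If $|\lambda|>1$, we let $\xi_0,\theta_0,n_0$ be the unmodified values. In both cases $z_0,X_0,Y_0$ denote values at $0$, and

$$w_0:=(1+\lambda)\xi_0.$$

Since $u(0)=(\lambda-v'(0))\xi_0+v(0)(\theta_0+n_0)$, estimate (4.4) shows that the linear map $\mathbf u(0)\mapsto(w_0,z_0)$ is the identity up to $o(1)$. We use $(w_0,z_0)$ as coordinates, and **we normalize $|w_0|+|z_0|\simeq1$**. For $k\ge0$ put

$$\varrho:=k+|\lambda|,\qquad\varrho_1:=|\lambda|+k\min\{1,k\}+k|z_0|\lesssim\varrho.$$

**Lemma 4.4.** *We have*

$$|Y_0|\preceq\varrho,\qquad|X_0|+|\theta_0|+|n_0|\preceq\varrho_1.\tag{4.5}$$

*For $k>0$ there is a real matrix $\mathcal N_\varepsilon(k)$ such that, for $|\lambda|\le1/(2L)$,*

$$(X_0,-Y_0)=k\,\mathcal N_\varepsilon(k)(w_0,z_0)+O^*\big((1+k)|\lambda|\big).\tag{4.6}$$

*If also $k\le1/(2L)$, then*

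$$(X_0,-Y_0)=k\,\mathcal N_\varepsilon(k)(w_0,z_0)+(\lambda w_0,0)+O^*\big(|\lambda|(\varrho+|z_0|+\varepsilon)\big).\tag{4.7}$$

*Proof.* The quantities $X_0,Y_0,n_0$ are linear in $(w_0,z_0)$. Their coefficients are $O^*(Q)$, and are analytic for $|\lambda|<1/L$. Define $\mathcal N_\varepsilon(k)$ by setting $\lambda=0$. Then (4.6) is Cauchy's estimate.

At $k=\lambda=0$, equations (4.1) and (4.2) give $n=X=Y=0$. The symmetry $(k,z)\mapsto(-k,-z)$ shows that the coefficients of $w_0$ in $X_0$ and $n_0$ are even in $k$. Cauchy's estimates in the polydisc $|k|,|\lambda|<1/L$ now give (4.5) for $\varrho\le1/(2L)$. For larger $\varrho$ we have $Q\preceq\varrho_1$, and (4.4) applies.

For (4.7), it remains to compute the $\lambda$-derivatives at the origin of the coefficients of $w_0$. Let $k=z_0=0$. Then $Y=n=0$, $m=\lambda\xi/v$, and $(X-vm)'=\lambda m$. Thus $X_0=\lambda\xi(0)$ to first order in $\lambda$.

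At $\lambda=0$, the solution with $w_0=1$ is the translation mode $u=\theta=-v'$, $\xi=1-v$. Hence $\partial_\lambda X_0=1-\varepsilon L$ at the origin. ∎

### 4.4. The response matrix of the precursor

We write limits of $\mathcal N_\varepsilon$ in the form

$$\mathcal N=\begin{pmatrix}K&-A\\T&-B\end{pmatrix}.$$

For $k>0$, let $\alpha\ge\beta>0$ be defined by

$$\alpha(\alpha+1)=k^2=\beta(\beta+\sigma).$$

**Lemma 4.5.** *Let $\varepsilon\to0$ and $0<k\to k_*<\infty$. Along a subsequence, $\mathcal N_\varepsilon(k)\to\mathcal N$, where*

$$0<T\le1,\qquad K+T>0,\qquad B\ge0,\qquad A+B>0.\tag{4.8}$$

*If $k_*>0$, then, with $\beta$ evaluated at $k_*$,*

$$k_*(TA-KB)<\big(1+\mu(\beta+k_*)\big)(K+T).\tag{4.9}$$

*Proof.* **Step 1: the limit system.** For any $\lambda$, the function $w:=u+P\xi=U+(1-v)\xi$ satisfies

$$w'-kz=g-\kappa\theta+P\xi',\qquad z'-kw=\Omega-kP\xi,\qquad w(0)=w_0+O^*(\varepsilon Q).\tag{4.10}$$

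Take $\lambda=0$ and fixed real data $(w_0,z_0)$. By (4.2), (4.3) and (4.10), $(w,z,X,Y)$ is bounded in $H^1(I)$, $n$ is bounded in $L^2(I)$, and $\|w-u\|\to0$.

We pass to weak limits and write $k$ for $k_*$. We obtain a two-dimensional real space $\mathcal S$ of solutions of

$$\begin{gathered}X=u'-kz-u,\qquad Y=\mu(z'-ku)-z,\qquad(1-e^x)n'=kz,\\X'=-e^xn-k(Y+z),\qquad Y'=-k(X+u),\end{gathered}\tag{4.11}$$

parametrized by $(u,z)(0)=(w_0,z_0)$.

If $k_*=0$, then $X=Y=0$, $u=w_0e^x$ and $z=z_0e^{\sigma x}$. Before the limit, integration of (4.2) gives

$$X_0=v(0)n(0)-k\int(Y+2z)\,dx,\qquad-Y_0=k\int(X+u)\,dx,$$

with $v(0)n(0)=O^*(\varepsilon k)$. Hence $(K,A,T,B)=(0,2\mu,1,0)$, and (4.8) holds.

Now let $k_*>0$. Put

$$Z:=-Y/k,\qquad W:=z/k,\qquad R:=Z-W,\qquad F:=e^xn,$$

and $\mathcal L_j:=-\partial_x^2+j\partial_x+k^2$. Then (4.11) becomes

$$\mathcal L_1Z=F=\mathcal L_\sigma R,\qquad(1-e^x)n'=k^2W,\qquad X=R'-\sigma R,\qquad u=Z'-X.\tag{4.12}$$

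**Step 2: positivity.** We claim that $(W(0),Z'(0))$ also parametrizes $\mathcal S$, and that $W,Z'\ge0$ when both numbers are nonnegative.

We have $\mathcal L_\sigma W=(\sigma-1)Z'$ and $\mathcal L_1Z'=F'$. Let $\mathcal G_j$ be the positive Dirichlet Green operator of $\mathcal L_j$ on $\mathbb R_-$. Then

$$Z'=Z'(0)e^{(1+\alpha)x}+\mathcal G_1F',\qquad W=W(0)e^{(\sigma+\beta)x}+(\sigma-1)\mathcal G_\sigma Z'.$$

The map $W\mapsto F'=e^x(n+n')$ preserves positivity. So does the map $\mathcal TW:=(\sigma-1)\mathcal G_\sigma\mathcal G_1F'$. The possible $1/|x|$ singularity of $F'$ is harmless, because the Green function vanishes at $0$.

We have $k^2\int\mathcal G_\sigma f=\int(1-e^{\beta x})f$, and $1-e^{\beta x}\le1-e^{\alpha x}$. The bounded solution of $-h''-h'+k^2h=1-e^{\alpha x}$ with $h(0)=0$ is

$$h=\frac{1-e^{\alpha x}}{k^2}+\frac{xe^{\alpha x}}{1+2\alpha}.$$

It satisfies

$$-h'=\frac{e^{\alpha x}}{1+2\alpha}\Big(\frac\alpha{1+\alpha}+\alpha|x|\Big)\le\frac{e^{-1/(1+\alpha)}}{1+2\alpha}\le\frac1e.$$

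Since $\int F=k^2\int W$, for $W\ge0$ we obtain

$$\int\mathcal TW\le\frac{\sigma-1}{k^2}\int hF'=-\frac{\sigma-1}{k^2}\int h'F\le\frac2e\int W.$$

Thus $\mathcal T$ is a positive strict contraction on unweighted $L^1(\mathbb R_-)$. The claim follows from the Neumann series.

**Step 3: moments.** Put $F_b:=\int e^{bx}F\,dx$ for $b\ge0$. Multiplying (4.12) by $e^{\alpha x}$ and $e^{\beta x}$ and integrating gives

$$Z'(0)=(1+\alpha)Z(0)-F_\alpha,\qquad X(0)=\beta R(0)-F_\beta.\tag{4.13}$$

Integrating $Z'=u'-k^2W$ gives $F_0=u(0)-Z(0)$. Therefore

$$F_0-F_\beta+F_\alpha=\alpha Z(0)-\beta R(0).$$

Suppose $W\ge0$. Then $F_b$ is nonincreasing in $b$, while

$$(1+b)F_b=k^2\int\frac{1-e^{(1+b)x}}{1-e^x}W\,dx$$

is nondecreasing. It follows that

$$F_\alpha\le\alpha Z(0)-\beta R(0)\le F_0,\qquad F_0\le(1+\beta)F_\beta\le(1+\alpha)F_\alpha.\tag{4.14}$$

**Step 4: two solutions.** Let solution I have $W(0)=0$ and $Z'(0)>0$, normalized by $Z(0)=R(0)=1$. Put $\Delta:=\alpha-\beta$. Then

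$$\Delta(1+\alpha+\beta)=(\sigma-1)\beta\le2\beta,$$

and in particular $\Delta^2<\beta$. By (4.14),

$$F_\alpha\le\Delta,\qquad0\le F_\beta-F_\alpha\le\Delta^2,\qquad F_\beta\le\frac{2\beta}{1+\beta}.$$

By (4.13), the boundary values of solution I satisfy

$$1\le u^{\rm I}<1+\alpha,\qquad X^{\rm I}\ge\frac{\beta(\beta-1)}{1+\beta}>-\frac\alpha{1+\beta}>-k.\tag{4.15}$$

Next consider the solution with $W(0)=1$ and $Z'(0)=0$. By (4.13) and (4.14), $0\ge Z(0)+\beta R(0)=1+(1+\beta)R(0)$. Hence $R(0)<0$.

Adding a positive multiple of solution I gives a solution II with $W\ge0$, $R(0)=0$ and $Z(0)=W(0)=1$. With $\Phi:=F_\beta^{\rm II}$, we have

$$u^{\rm II}\ge1+\alpha,\qquad X^{\rm II}=-\Phi,\qquad\frac\alpha{1+\beta}\le\Phi\le\frac{k^2}{1+\beta}.\tag{4.16}$$

We insert both solutions in $(X,-Y)(0)=k\mathcal N(u,z)(0)$. This gives

$$T=\frac1{u^{\rm I}},\qquad K=\frac{X^{\rm I}}{ku^{\rm I}},\qquad kB=\frac{u^{\rm II}}{u^{\rm I}}-1,\qquad k^2(A+B)=\Phi+X^{\rm I}+kB(X^{\rm I}+k).$$

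Now (4.8) follows from (4.15) and (4.16).

Finally $k^2u^{\rm I}(TA-KB)=\Phi+X^{\rm I}$, so (4.9) is equivalent to

$$\Phi<k+\mu(\beta+k)(X^{\rm I}+k).$$

If $k\le1+\beta$, this holds because $\Phi\le k$. Otherwise $(1+\beta)^2<k^2\le\beta(\beta+3)$, so $\beta>1$ and $k<\beta+3/2$. Then $X^{\rm I}>0$, $\mu(\beta+k)>1$ and $\Phi<5k/4$, and the inequality holds again. ∎

**Lemma 4.6.** *Let $k\ge1$ and $|\lambda|\le k$, and put $s_\infty:=2\mu/(1+\mu)$. Both $X_0/k$ and $-Y_0/k$ equal*

$$s_\infty(w_0-z_0)+O(1/k)+O^*(|\lambda|/k+\varepsilon k).\tag{4.17}$$

*Proof.* Here $Q\simeq k$. Write $\check f=\int_{-\infty}^0e^{kx}f\,dx$. By (4.2),

$$X'+kY=\lambda U/v+v'n-kz,\qquad Y'+kX=\lambda z/v-ku.$$

By (4.3) and (4.4), the integrals of the right sides against $e^{kx}$ and against $k|x|e^{kx}$ are $O(1)+O^*(|\lambda|)$. Up to errors of this size, we obtain

$$X_0+Y_0=0,\qquad k(\check X+\check Y)=0,\qquad X_0=k(\check X-\check Y).$$

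By (4.10),

$$(\partial_x+k)(w-z)=X-\sigma Y+u-\sigma z-\kappa\theta+P\xi'+kP\xi.$$

We integrate against $e^{kx}$ and use $P\le\kappa\le\gamma\varepsilon/v$. This gives

$$w_0-z_0=\check X-\sigma\check Y+O(1/k)+O^*(\varepsilon k).$$

Since $s_\infty=2/(1+\sigma)$, the lemma follows. ∎

For $k_*=\infty$ we therefore define $\mathcal N$ by $K=A=T=B=s_\infty$. This matrix also satisfies (4.8).

### 4.5. Estimates in the thin layer and downstream

Consider an eigenfunction with $(k,\lambda)\in\mathcal F$, $|\lambda|\le\varepsilon^{-3/8}$ and $k\le\varepsilon^{-19/20}$. By Lemma 2.2, its restriction to $\mathbb R_-$ is the solution of Lemma 4.3. Uniqueness for ordinary differential equations gives $\mathbf u(0)\ne0$, so the normalization $|w_0|+|z_0|\simeq1$ is possible. On $x\ge0$ we use the displacement with $\xi(0)=\xi_0$. By complex conjugation we may assume $\operatorname{Im}\lambda\ge0$.

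By Lemma 2.2, there are $q$ and $p$ with positive real part such that

$$\mu(q^2-k^2)=\frac\lambda\varepsilon+q,\qquad p^2-k^2=\frac{(\lambda+\varepsilon p)^2}{\varepsilon(\lambda+\varepsilon p+\kappa_+)}.\tag{4.18}$$

Explicitly, $q=\sigma/2+(\sigma^2/4+k^2+\sigma\lambda/\varepsilon)^{1/2}$. Hence, with $\beta=0$ if $k=0$,

$$0\le\arg q\le\frac\pi4,\qquad\operatorname{Re}q\ge\sigma+\beta>k,\qquad|q|\simeq1+k+|\lambda/\varepsilon|^{1/2}.\tag{4.19}$$

Put $\omega:=|\lambda|/\sqrt{\varepsilon(1+|\lambda|)}$. The second equation in (4.18) gives

$$|p^2-k^2|\lesssim\omega^2+\varepsilon|p|^2,\qquad|p|\lesssim k+\omega.\tag{4.20}$$

In particular $\varepsilon(|p|+|q|)\lesssim\varepsilon^{1/20}$.

**Lemma 4.7.** *We have*

$$\Big(\frac\lambda\varepsilon+q\Big)\tilde z+q\tilde Y(q)-k\tilde X(q)=0,\tag{4.21}$$

$$\Big(\frac\lambda\varepsilon+p\Big)\tilde U+p\tilde X(p)-k\tilde Y(p)=0,\tag{4.22}$$

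*where, for $s=p,q$,*

$$\begin{gathered}\tilde z=z_0+O^*(\varepsilon k),\qquad\tilde U=\lambda\xi_0+O^*(\varepsilon\varrho_1),\\(\tilde X,\tilde Y)(s)=(X_0,Y_0)+O^*\big(|\lambda|(|\lambda\xi_0|+|z_0|)+\varepsilon\varrho(1+|\lambda|)\big),\\|(\tilde X,\tilde Y)(p)-(\tilde X,\tilde Y)(q)|\preceq\varepsilon\varrho|p-q|.\end{gathered}\tag{4.23}$$

*Proof.* **Step 1: bounds in the layer.** All unknowns are bounded on $x\ge0$. Put

$$[f]:=\sup_{x\ge0}e^{-x/(4\varepsilon L)}|f(x)|,\qquad\mathsf b:=[X]+[\theta]+[n].$$

We have $[f]\le|f(0)|+4\varepsilon L[f']$. Since $\operatorname{Re}\lambda\ge0$ and $v\ge\varepsilon$, we also have $[f]\le|f(0)|+4L[Df]$, and likewise with $D+\kappa$ in place of $D$. Thus (4.1) and (4.2) give

$$\begin{aligned}
&[\xi]\lesssim|\xi_0|+\varepsilon L\mathsf b,\qquad[U]\lesssim|\lambda\xi_0|+\varepsilon L(\mathsf b+k[z]),\\
&[z]\lesssim|z_0|+\varepsilon L([Y]+k[U]+k[\xi]),\\
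&[\theta]\lesssim|\theta_0|+L([X]+[U]),\qquad[n]\lesssim|n_0|+Lk[z],\\
&[X]\lesssim|X_0|+L|\lambda|[U]+\varepsilon L(\mathsf b+k[Y]+k[z]),\\
&[Y]\lesssim|Y_0|+L|\lambda|[z]+\varepsilon Lk(\mathsf b+[U]+[\xi]).
\end{aligned}$$

Let $\mathsf a:=[\xi]+[U]+[z]$. Using (4.5) and $\varepsilon Q\lesssim\varepsilon^{1/20}$, we obtain

$$\mathsf b+[Y]\preceq\varrho(1+\mathsf a),\qquad\mathsf a\lesssim1+\varepsilon L(\mathsf b+[Y]).$$

Hence $\mathsf a\lesssim1$ and $\mathsf b+[Y]\preceq\varrho$. Inserting this once more gives

$$[z]\preceq|z_0|+\varepsilon\varrho,\qquad[U]\preceq|\lambda\xi_0|+\varepsilon\varrho,\qquad\mathsf b\preceq\varrho_1.\tag{4.24}$$

By Lemma 2.1(3), for any $f$,

$$\int_0^\infty\Big(|v'|+|\kappa-\kappa_+|+\frac{v-\varepsilon}\varepsilon\Big)\Big(1+\frac x\varepsilon\Big)|f|\,dx\preceq\varepsilon[f].\tag{4.25}$$

**Step 2: Laplace transform.** Let $s\in\{p,q\}$, $\Lambda=\lambda+\varepsilon s$ and $\widehat f=\int_0^\infty e^{-sx}f\,dx$. Define

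$$R_1:=\lambda(v^{-1}-\varepsilon^{-1})U+v'n,\qquad R_2:=\lambda(v^{-1}-\varepsilon^{-1})z+kv'\xi,$$

$$\tilde X:=X_0+\widehat{R_1},\qquad\tilde Y:=Y_0+\widehat{R_2},\qquad\tilde z:=z_0-k\widehat{v'\xi}.$$

Transforming (4.2) and the last equation of (4.1), we obtain

$$\frac\Lambda\varepsilon\widehat U=s\widehat G+\mu k\widehat\Omega-\tilde X,\qquad\frac\Lambda\varepsilon\widehat z=k\widehat G+\mu s\widehat\Omega-\tilde Y,\qquad s\widehat z-k\widehat U=\widehat\Omega+\tilde z.\tag{4.26}$$

Write $D\theta=\lambda\theta+(v\theta)'-v'\theta$. By (4.24) and (4.25),

$$\widehat{D\theta}=\Lambda\widehat\theta+O^*(\varepsilon\varrho_1),\qquad\widehat G=(\Lambda+\kappa_+)\widehat\theta+O^*(\varepsilon\varrho_1).$$

Since $|\Lambda|\le|\Lambda+\kappa_+|$, the equation for $U'$ in (4.1) gives

$$s\widehat U-k\widehat z=\frac\Lambda{\Lambda+\kappa_+}\widehat G+\tilde U,\qquad\tilde U=\lambda\xi_0+O^*(\varepsilon\varrho_1).\tag{4.27}$$

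Eliminating $\widehat U$ and $\widehat z$ from (4.26) and (4.27), we find

$$\Big(\mu(s^2-k^2)-\frac\Lambda\varepsilon\Big)\widehat\Omega=\frac\Lambda\varepsilon\tilde z+s\tilde Y-k\tilde X,$$

$$\Big(s^2-k^2-\frac{\Lambda^2}{\varepsilon(\Lambda+\kappa_+)}\Big)\widehat G=\frac\Lambda\varepsilon\tilde U+s\tilde X-k\tilde Y.$$

Take $s=q$ in the first identity and $s=p$ in the second. This proves (4.21) and (4.22). The bounds (4.23) follow from (4.24), (4.25) and $|e^{-px}-e^{-qx}|\le x|p-q|$. ∎

### 4.6. Proof of Proposition 3.2

Suppose that eigenfunctions exist along a sequence $\varepsilon\to0$, with frequencies $(k,\lambda)\in\mathcal F$ depending on $\varepsilon$. By Lemma 4.1 we are in the setting of Section 4.5. We pass to subsequences freely.

**Step 1: $|\lambda|\le\varepsilon^{1/4}k$.** Suppose not. Then

$$\varrho\lesssim\varepsilon^{-1/4}|\lambda|\lesssim\varepsilon^{1/16}\omega,\qquad|q|\lesssim\varepsilon^{-11/16}.$$

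By (4.5) and (4.23), $|\tilde X|+|\tilde Y|+|\tilde U|\preceq\varrho$. Since $|\lambda/\varepsilon+q|\ge|\lambda|/\varepsilon$, relation (4.21) gives

$$|z_0|\preceq\varepsilon^{3/4}|q|+\varepsilon k\lesssim\varepsilon^{1/20}.$$

Relation (4.22) and (4.20) give $\omega^2|w_0|\preceq(\varrho+\omega)\varrho$, so $|w_0|\preceq\varepsilon^{1/16}$. This contradicts the normalization.

Thus $k>0$ and $\varrho\simeq k$. Let $k\to k_*\in[0,\infty]$, and put

$$\mathsf p:=\frac pk,\qquad\mathsf q:=\frac qk,\qquad\Gamma:=\frac{\lambda^2}{\varepsilon k^2(1+\lambda)}.$$

By (4.6), Lemmas 4.5 and 4.6, and (4.23),

$$k^{-1}(\tilde X,-\tilde Y)=\mathcal N(w_0,z_0)+o(1).$$

Relations (4.21) and (4.22) become

$$\mu(\mathsf q-\mathsf q^{-1})\tilde z=Tw_0-Bz_0+\mathsf q^{-1}(Kw_0-Az_0)+o(1),\tag{4.28}$$

$$\Gamma w_0+\mathsf p(Kw_0-Az_0)+Tw_0-Bz_0=o(1+|\mathsf p|).\tag{4.29}$$

By (4.20), $|\mathsf p|\lesssim1+|\Gamma|^{1/2}$. There are three cases.

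**Step 2: $\mathsf q$ is bounded and $k_*<\infty$.** By (4.19), $k_*>0$ and $\lambda=O(\varepsilon)$. Hence $\Gamma\to0$ and $\mathsf p\to1$. Let $\mathsf q\to\mathsf q_*$. The limit of (4.28)–(4.29) has a nonzero solution, so its determinant vanishes:

$$(\mathsf q_*-1)\big[\mu(\mathsf q_*+1)(K+T)-(TA-KB)\big]=0.$$

Both factors have positive real part, by (4.19) and (4.9). This is a contradiction.

**Step 3: $\mathsf q$ is bounded and $k_*=\infty$.** Now $|\lambda|\lesssim\varepsilon k^2$, so $\Gamma$ and $\mathsf p$ are bounded. Put

$$\chi:=\frac{\lambda+\varepsilon p}{\lambda+\varepsilon p+\kappa_+},\qquad r:=\frac{p-k}{q-k}=\chi\,\frac{\mu(q+k)-1}{p+k-\chi},$$

where the last equality follows from (4.18). Both quantities are bounded. Denote limits by a star, and put

$$e_*:=\lim\frac\lambda{1+\lambda},\qquad X_*:=s_\infty(w_*-z_*).$$

From (4.28), $X_*=\mu(\mathsf q_*-1)z_*$. Hence

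$$2w_*=\big((1+\mu)\mathsf q_*+1-\mu\big)z_*,\qquad z_*\ne0.$$

The two limit relations coincide when $\mathsf q_*=1$, so we use a divided difference. Add (4.21) and (4.22), and divide by $k(q-k)$. Use $\lambda/\varepsilon+p=\mu(q^2-k^2)+p-q$, the bound $|p-q|\lesssim|q-k|$, and the last estimate in (4.23). In the limit,

$$\mu(\mathsf q_*+1)(z_*+e_*w_*)+(r_*-1)X_*=0.$$

Since $r_*(\mathsf q_*-1)=\mathsf p_*-1$, this is

$$(\mathsf q_*+1)e_*w_*+(\mathsf p_*+1)z_*=0.$$

As $\operatorname{Re}\mathsf p_*\ge0$, we obtain $e_*\ne0$ and

$$\frac{(\mathsf q_*+1)\big((1+\mu)\mathsf q_*+1-\mu\big)}{\mathsf p_*+1}+\frac2{e_*}=0.\tag{4.30}$$

The numerator lies in the closed first quadrant, by (4.19) and $\mu\le1$. Next,

$$\mathsf p_*^2=1+\mu\chi_*(\mathsf q_*^2-1).$$

Here $\mathsf q_*^2-1=\lim\sigma\lambda/(\varepsilon k^2)$ lies in the closed first quadrant, and $\chi_*=\lim\lambda/(\lambda+\gamma)$ is zero or has argument in $[0,\pi/2)$. Hence $\mathsf p_*$ lies in the first quadrant too.

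The first term of (4.30) therefore has nonnegative real part. Since $\operatorname{Re}(1/e_*)\ge1$, this is a contradiction.

**Step 4: $|\mathsf q|\to\infty$, leading order.** By (4.28), $z_0\to0$, so we may normalize $w_0=1$. Since $\varepsilon|q|L^C\to0$, (4.23) and (4.28) give

$$z_0=\frac{T+o(1)}{\mu\mathsf q}.\tag{4.31}$$

By (4.29), $|\Gamma|\lesssim1+|\Gamma|^{1/2}$. Thus $\Gamma$ and $\mathsf p$ are bounded.

We claim that $\lambda\to0$. For $k_*<\infty$ this follows from Step 1. For $k_*=\infty$ it follows from the boundedness of $\Gamma$, because $|\lambda|/(\varepsilon k^2)\to\infty$.

Hence $\zeta:=\lambda/(\sqrt\varepsilon\,k)$ is bounded. By (4.18) and (4.29), the limits satisfy

$$\zeta_*^2=\gamma(\mathsf p_*^2-1),\qquad\gamma(\mathsf p_*^2-1)+K\mathsf p_*+T=0.$$

By (4.8) and $\gamma>1$, this quadratic polynomial in $\mathsf p_*$ is negative at $0$ and positive at $1$. Since $\operatorname{Re}\mathsf p_*\ge0$, the limit $\mathsf p_*$ is its larger root. Consequently

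$$0<\mathsf p_*<1,\qquad2\gamma\mathsf p_*+K>0,\qquad A\mathsf p_*+B>0,\qquad\zeta_*\in i(0,\infty).\tag{4.32}$$

This is the neutral corrugation wave.

**Step 5: the next order.** Put $\delta:=\sqrt\varepsilon\,|q|$. Since $|\lambda|\simeq\sqrt\varepsilon\,k$ and $k=o(|q|)$, (4.19) gives

$$\delta\simeq\sqrt\varepsilon+|\lambda|^{1/2}\simeq\sqrt\varepsilon+\varepsilon^{1/4}k^{1/2}\to0,\qquad|z_0|\simeq\frac k{|q|}\simeq\frac{|\lambda|}\delta\lesssim\delta.\tag{4.33}$$

In particular $\lambda=o(\delta)$. We claim that there are **real** matrices $\mathcal N^\varepsilon\to\mathcal N$ such that

$$k^{-1}(\tilde X,-\tilde Y)=\mathcal N^\varepsilon(1,z_0)+(\sqrt\varepsilon\,\zeta,0)+o(\delta),\qquad\tilde U=\lambda(1+o(\delta)).\tag{4.34}$$

By (4.23), replacing $(\tilde X,\tilde Y)/k$ by $(X_0,Y_0)/k$ costs $O^*(\sqrt\varepsilon\,\delta)=o(\delta)$. Also

$$\tilde U/\lambda-1=O(|\lambda|)+O^*\big(\sqrt\varepsilon\,(\delta+\min\{1,k\})\big).$$

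The claim now follows in three ranges of $k$.

- If $k\le\varepsilon^{1/4}$, use (4.7) with $\mathcal N^\varepsilon=\mathcal N_\varepsilon(k)$. The remaining errors are $O^*(\varepsilon^{3/4})$, while $\delta\gtrsim\varepsilon^{1/2}$.
- If $\varepsilon^{1/4}\le k\le\varepsilon^{-1/4}$, use (4.6) with the same matrix. The errors are $O^*(\sqrt\varepsilon+\delta^2)$, while $\varepsilon^{3/8}\lesssim\delta\lesssim\varepsilon^{1/8}$.
- If $k\ge\varepsilon^{-1/4}$, use (4.17) with $\mathcal N^\varepsilon=\mathcal N$. Since $\varepsilon k\lesssim\sqrt\varepsilon$, the errors are $O(\varepsilon^{1/4}+|\lambda|)$, while $\delta\gtrsim\varepsilon^{1/8}$.

In the last two ranges the term $\sqrt\varepsilon\,\zeta$ is itself $o(\delta)$.

Put $\Xi:=\zeta^2+2\sqrt\varepsilon\,\zeta\mathsf p$. Inserting (4.34) and (4.31) in (4.22) gives

$$\Xi+K^\varepsilon\mathsf p+T^\varepsilon-\frac{T(A\mathsf p_*+B)}{\mu\mathsf q}=o(\delta),\tag{4.35}$$

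where $K^\varepsilon$ and $T^\varepsilon$ are the real entries of the first column of $\mathcal N^\varepsilon$. From (4.18),

$$\Xi=\gamma(\mathsf p^2-1)+o(\delta).\tag{4.36}$$

Since $\operatorname{Re}\lambda\ge0$ and $\operatorname{Im}\lambda\ge0$, we have $\operatorname{Im}\zeta^2\ge0$. By (4.32), $\operatorname{Im}\Xi\ge c\sqrt\varepsilon$.

Take imaginary parts in (4.35), and eliminate $\operatorname{Im}\mathsf p$ by (4.36). We obtain

$$\Big(1+\frac{K^\varepsilon}{2\gamma\operatorname{Re}\mathsf p}\Big)\operatorname{Im}\Xi+\frac{T(A\mathsf p_*+B)}\mu\,\frac{k\operatorname{Im}q}{|q|^2}=o(\delta).$$

Both coefficients have positive limits, by (4.32). Hence

$$\sqrt\varepsilon+\frac{k\operatorname{Im}q}{|q|^2}=o(\delta),\tag{4.37}$$

and both terms on the left are nonnegative.

If $q$ is bounded, the first term is comparable to $\delta$. If $|q|\to\infty$, then $\mu q^2=(1+o(1))\lambda/\varepsilon$, so $\arg q\to\pi/4$ and $\delta^2\simeq|\lambda|$. By (4.33), the second term is then comparable to $\delta$. In either case (4.37) is false.

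All cases are excluded, and Proposition 3.2 is proved. ∎
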